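\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\cal O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\begin{center}
\Large \bf Pluricanonical forms with a pole\\ and non-rationality of divisors
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.5cm}

\begin{quote}\small
Let $X$ be a smooth ample divisor on an arbitrary smooth projective variety
$P$ of dimension at least four. We show that $X$ is non-rational as soon as
$|2K_P+3X|\neq\emptyset$. No generality is required of $X$ or $P$. The
criterion comes from a structure theorem: if $X$ is rationally connected,
then every Mori fibre space birational to $X$ is a divisor on a Mori fibre
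space, with the same base, birational to $P$. The proof uses the minimal
model program on the ambient variety.
\end{quote}
\vspace{0.5cm}

\noindent 0. Introduction

0.1. The main result

0.2. Extending Mori fibre spaces

0.3. Scheme of the proof

0.4. Historical remarks

\noindent 1. Models of the ambient variety

1.1. Separating the zeros from the pole

1.2. The canonical class of a model

1.3. Extremal rays

\noindent 2. Lifting ample classes

2.1. Flips away from the divisor

2.2. Removing the zeros

2.3. The volume estimate

\noindent 3. The main construction

3.1. Choice of the polarization

3.2. The program on the ambient variety

3.3. Restriction to the divisor

\noindent 4. Applications

4.1. Fibres and discriminants

4.2. Examples

\section*{Introduction}

\subsection{The main result}

We work over ${\mathbb C}$. A variety is {\it ruled} if it is birational to
$\PP^1\times S$ for some $S$.

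\medskip
{\bf Theorem 1.} {\it Let $X$ be a smooth ample divisor on a smooth
projective variety $P$, $\dim P\geq 4$.

{\rm (i)} If $|2K_P+3X|\neq\emptyset$, then $X$ is non-rational. If moreover
$X$ is rationally connected, then it is not ruled.

{\rm (ii)} If $|K_P+2X|\neq\emptyset$ and $X$ is rational, then $P$ is
rational.}

\medskip
Ampleness can be replaced by a condition on Picard groups (Theorem 3 below).
In that form the criterion covers several classes of varieties that are
usually treated by different methods.

\medskip
{\bf Corollary 1.} {\it Each of the following varieties is non-rational, and
is not ruled if it is rationally connected:

{\rm (i)} a smooth divisor $X$ on a rational homogeneous space $P$,
$\dim P\geq4$, such that $2K_P+3X$ is nef (for instance, a divisor of degree
$d\geq 2N/3$ on a Grassmannian $G(k,N)$);

{\rm (ii)} a smooth Fano complete intersection of dimension $n\geq3$ and
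index $r$ with an equation of degree $d\geq 2r$ (for instance, a smooth Fano
hypersurface of degree $d\geq 2(n+2)/3$ in $\PP^{n+1}$);

{\rm (iii)} a cyclic cover of degree $k\geq2$ of a smooth projective variety
$Z$, $\dim Z\geq3$, defined by a smooth divisor in $|kL|$, where $L$ is ample
and $|2K_Z+(3k-2)L|\neq\emptyset$;

{\rm (iv)} a $\Q$-factorial hypersurface of degree $d\geq 2(n+2)/3$ in
$\PP^{n+1}$, $n\geq 3$, whose singularities are ordinary points of
multiplicity at most $2n/3$;

{\rm (v)} a standard conic bundle over a positive-dimensional base $S$, with
discriminant $\Delta$, such that $|2K_S+\Delta|\neq\emptyset$.}

\subsection{Extending Mori fibre spaces}

Pukhlikov [P1, 0.2] observes that a Fano hypersurface of index one behaves
like a variety with many differential forms, although it has none, and asks
for the reason. For non-rationality, and for much wider classes of
varieties, we find a form that is responsible. It lives on the ambient
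variety and has a pole along $X$.

From now on $X$ is a smooth projective rationally connected variety of
dimension $n\geq2$, and $m\geq1$ is an integer.

\medskip
{\bf Definition 1.} An {\it $m$-embedding} of $X$ is an embedding
$X\subset P$ as a divisor in a smooth projective variety such that

(a) the restriction $\Pic P\otimes\Q\to\Pic X\otimes\Q$ is surjective;

(b) some divisor in $|mK_P+(m+1)X|$ does not contain $X$.

\medskip
Thus $P$ carries an $m$-canonical form with a pole of order exactly $m+1$
along $X$ and with no other poles.

A {\it Mori fibre space} $\pi\colon Y\to S$ is the contraction of a
$K_Y$-negative extremal ray on a projective $\Q$-factorial terminal variety,
with $\dim S<\dim Y$. It is a {\it standard conic bundle} if $Y$ and $S$ are
smooth and every fibre is a plane conic.

\medskip
{\bf Theorem 2.} {\it Let $X\subset P$ be an $m$-embedding. Assume that
\begin{equation}
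m\geq2,\quad\mbox{or}\quad m=1\ \mbox{and $P$ is not birational to
$X\times\PP^1$.}\tag{$*$}
\end{equation}
Let $\chi\colon X\dashrightarrow Y$ be any birational map onto a Mori fibre
space $\pi\colon Y\to S$. Then there is a Mori fibre space $g\colon Q\to S$
containing $Y$ as a prime divisor, such that $g|_Y=\pi$, the pair $(Q,Y)$ is
purely log terminal with zero different, and
$$
mK_Q+(m+1)Y\sim0.
$$
Moreover, $\chi$ is induced by a birational map $P\dashrightarrow Q$.}

\medskip
The last relation makes $K_Q$ divisible by $m+1$. This restricts all Mori
fibre space structures on $X$ at once.

\medskip
{\bf Theorem 3.} {\it Let $X\subset P$ be an $m$-embedding.

{\rm (i)} If $m\geq2$, then $X$ is not ruled. If $m=1$ and $X$ is ruled, then
$P$ is birational to $X\times\PP^1$.

{\rm (ii)} If $m=2$, then $|2K_S+\Delta|\neq\emptyset$ for every standard
conic bundle $Y\to S$ birational to $X$. If $m\geq3$, then $X$ has no
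rational fibration into rational curves.

{\rm (iii)} There is a number $c(k)$, depending only on $k$, such that for
$m>c(k)$ the variety $X$ has no rational fibration into uniruled varieties of
dimension at most $k$.}

\medskip
Condition (a) cannot be dropped. The blow up of the nodes of a general
determinantal quartic threefold is rational, and satisfies (b) with $m=2$.
The case $m=1$ really is different, since there are smooth rational cubic
fourfolds, and for them $K_P+2X\sim0$.

\subsection{Scheme of the proof}

Fix the data of Theorem 2. The first step is elementary.

\medskip
{\bf Proposition 1.} {\it There is a sequence of blow ups $V_0\to P$ with
smooth centres such that the strict transform $W\subset V_0$ of $X$ is smooth
and satisfies {\rm (a)}, the induced map $\mu\colon W\to Y$ is a morphism,
and
$$
mK_{V_0}+(m+1)W\sim D_0,
$$
where $D_0$ is effective and disjoint from $W$.}

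\medskip
In particular,
\begin{equation}\label{normal}
W|_W\sim -mK_W .
\end{equation}
We now keep a neighbourhood of $W$ fixed and change the rest of $V_0$.

\medskip
{\bf Definition 2.} A {\it model} is a projective $\Q$-factorial klt variety
$V$ with a birational map $V_0\dashrightarrow V$ that identifies an open
neighbourhood of $W$ with an open subset of $V$. A model is {\it balanced} if
the $m$-canonical form with divisor $D_0-(m+1)W$ on $V_0$ has divisor
$-(m+1)W$ on $V$.

\medskip
The central fact is a Lefschetz theorem for ample cones. Note that $W$ is an
arbitrarily complicated blow up of $X$, and its normal bundle need not be nef
or big.

\medskip
{\bf Proposition 2.} {\it For every non-empty open subset ${\cal U}$ of the
ample cone of $W$ there are a balanced terminal model $V$ and an ample
$\R$-divisor $A$ on $V$ with $A|_W\in{\cal U}$.}

\medskip
Proposition 1 is proved in Section 1 and Proposition 2 in Section 2. In
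Section 3 we choose ${\cal U}$ so that adjunction on $W$ leads to $Y\to S$,
and run the minimal model program on $V$ with scaling of $A$. Its output is
the space $Q$ of Theorem 2. Theorem 3 and Corollary 1 are deduced in
Section 4.

\medskip
{\bf Proof of Theorem 1, assuming Theorem 3.} We may suppose that $X$ is
rationally connected. Condition (a) holds by the Lefschetz theorem. Let $m=2$
or $m=1$, and write $mK_P+(m+1)X\sim G+jX$, where $G$ is effective and does
not contain $X$, and $j\geq0$. For a free rational curve $C\subset X$ through
a general point,
$$
0\leq G\cdot C=mK_X\cdot C+(1-j)X\cdot C .
$$
Since $K_X\cdot C<0<X\cdot C$, we get $j=0$. So $X\subset P$ is an
$m$-embedding, and Theorem 3 (i) applies. Q.E.D.

\subsection{Historical remarks}

The work of Iskovskikh and Manin [IM], Pukhlikov [P1] and de Fernex [dF] led
to superrigidity of all smooth Fano hypersurfaces of index one and dimension
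at least three. Zhuang [Z] treated complete intersections of index one whose
dimension is large compared with the codimension. For index two, the Mori
fibre space structures on a general hypersurface of large dimension are
described in [P2].

Degeneration methods reach higher indices, for very general members of a
family. For hypersurfaces our bound is essentially that of Koll\'ar [K1] and
Totaro [T]. Much better bounds for very general hypersurfaces are due to
Schreieder [Sch] and Hotchkiss [H].

Quantum cohomology has recently given non-rationality of all smooth members
of many families of threefolds and fourfolds [CCKKM, CHL]. Katzarkov and
Kontsevich ask whether every smooth Fano complete intersection with $d>r$ is
non-rational, and [CHL] confirms this in dimension four. Corollary 1 (ii)
answers the question in all dimensions $n\geq 3$ when $d\geq2r$. We do not
settle the range $r<d<2r$, and we make no claim about uniqueness of Mori fibre
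space structures.

Over a rational surface, Corollary 1 (v) is the non-rationality assertion of
Shokurov's conjecture. It was proved by quantum methods in [CKPZ]; see also
[PS]. Sarkisov's classical condition [Sa] concerns $4K_S+\Delta$. Systems of
the form $|aK_P+bX|$ have been used since Coolidge to study $X$ up to
birational maps {\it of the ambient variety}; see [MP]. In Theorem 2 the map
$\chi$ is given on $X$ only.

Several ingredients of the proof are borrowed. Comparing the extremal rays of
a manifold with those of an ample divisor goes back to Wi\'sniewski [W]; see
also [AO] and the survey [BI]. The inequality in Lemma 2 is Mori's [Mo]. The
restriction argument of Section 3.3 is familiar from the theory of flips;
compare [HM].

We use the standard results of [KM], the Kawamata--Viehweg vanishing theorem
for Weil divisors [KMM, 1-2-5 and 1-2-6], and the following two results of
[BCHM, 1.4.2 and 1.4.3]. For a projective $\Q$-factorial klt pair with big
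boundary, the minimal model program with scaling of an ample divisor exists
and terminates. A projective variety with canonical singularities has a
projective $\Q$-factorial crepant terminal modification.

\section{Models of the ambient variety}

Here we prove Proposition 1 and study the extremal rays of balanced models.
Assumption $(*)$ is in force throughout Sections 1--3.

\subsection{Separating the zeros from the pole}

Let $G\in|mK_P+(m+1)X|$ be a divisor not containing $X$. Let $Z\subset X$ be
smooth and irreducible, of codimension $c\geq1$ in $X$. If $c=1$, assume that
$Z$ lies in the support of $G$. Let $\sigma\colon P'\to P$ be the blow up of
$Z$, with exceptional divisor $E$. The strict transform $X'$ is the blow up of
$X$ along $Z$. We have $K_{P'}=\sigma^*K_P+cE$ and $X'=\sigma^*X-E$, so that
$$
mK_{P'}+(m+1)X'\sim G':=\sigma^*G+(mc-m-1)E .
$$
If $c\geq2$, the last coefficient is at least $m-1\geq0$. If $c=1$, it equals
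$-1$, and $\sigma^*G$ contains $E$. In both cases $G'$ is effective and does
not contain $X'$. Condition (a) is preserved, because $\Pic X'$ is generated
by $\Pic X$ and $E|_{X'}$.

By Hironaka's theorem, a sequence of such blow ups with $c\geq2$ makes $\chi$
a morphism and makes all components of $G|_X$ smooth. Now blow up one of these
components, say $Z$. This does not change the divisor $X$, and it replaces
$G|_X$ by $G|_X-Z$. After finitely many steps $G|_X=0$, so $G$ is disjoint
from $X$. Q.E.D. for Proposition 1.

\subsection{The canonical class of a model}

Let $\omega$ be the rational $m$-canonical form with divisor $D_0-(m+1)W$ on
$V_0$. It is regular on the smooth variety $V_0\setminus W$. Hence it has
non-negative order along every prime divisor over $V_0$ whose centre is not
contained in $W$.

On any model $V$, the divisor $W$ lies in the smooth locus. By the previous
remark, the divisor of $\omega$ on $V$ is $D-(m+1)W$, where $D$ is effective
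and disjoint from $W$. Thus
\begin{equation}\label{canonical}
K_V\sim_{\Q}\frac1m D-\kappa W,\qquad \kappa=\frac{m+1}{m}>1 .
\end{equation}
The model is balanced exactly when $D=0$.

A balanced model has canonical singularities. Indeed, it is smooth along $W$,
and a divisor whose centre is not contained in $W$ has discrepancy
$\frac1m\mathop{\rm ord}\omega\geq0$.

\subsection{Extremal rays}

Assumption $(*)$ enters only through the following lemma.

\medskip
{\bf Lemma 1.} {\it Let $Q$ be a projective $\Q$-factorial klt variety
birational to $P$. Let $W'\subset Q$ be a prime divisor birational to $X$,
with $mK_Q+(m+1)W'\sim0$. Then $Q$ has no $K_Q$-negative contraction whose
general fibre is a curve.}

\medskip
{\bf Proof.} A general fibre $R$ would be a smooth rational curve in the
smooth locus of $Q$, with $K_Q\cdot R=-2$. Then $W'\cdot R=2m/(m+1)$ is an
integer, so $m=1$ and $W'$ is a birational section. Hence $Q$ is birational to
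$X\times\PP^1$, contrary to $(*)$. Q.E.D.

\medskip
{\bf Lemma 2.} {\it On a balanced model $V$, every $K_V$-negative extremal ray
contains the class of a curve lying in $W$.}

\medskip
{\bf Proof.} Let $f$ be the contraction of the ray. By (\ref{canonical}), $W$
is $f$-ample. Suppose that $f$ contracts no curve in $W$. Then all fibres of
$f$ have dimension at most one, and $f$ is birational by Lemma 1. Let $R$ be
an irreducible curve contracted by $f$. Since $W$ is Cartier, $W\cdot R\geq1$,
and therefore
\begin{equation}\label{long}
K_V\cdot R\leq-\kappa<-1 .
\end{equation}
Also $R$ meets $W$, so it is not contained in the singular locus of $V$.

The vanishing theorem gives $R^1f_*\OO_V=0$ and, as $f$ is birational,
$R^1f_*\omega_V=0$. The functor $R^1f_*$ is right exact, because the fibres
have dimension at most one. It follows that $H^1(R,\OO_R)=0$, so
$R\cong\PP^1$. It also follows that $H^1(R,{\cal L})=0$ for the line bundle
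$$
{\cal L}=(\omega_V\otimes\OO_R)/\mbox{torsion},
$$
so $\deg{\cal L}\geq-1$. If $k>0$ and $kK_V$ is Cartier, the natural map
${\cal L}^{\otimes k}\to\OO_V(kK_V)|_R$ is non-zero. Thus
$K_V\cdot R\geq\deg{\cal L}\geq-1$, which contradicts (\ref{long}). Q.E.D.

\medskip
{\bf Corollary 2.} {\it Let $B$ be a nef $\R$-divisor on a model $V$.

{\rm (i)} If $s\geq0$ and $(B+sW)|_W$ is nef, then $B+sW$ is nef.

{\rm (ii)} If $V$ is balanced, the same holds for $s<0$.

{\rm (iii)} If $V$ is balanced and $B|_W$ is ample, then every irreducible
curve $R$ with $B\cdot R=0$ is disjoint from $W$.}

\medskip
{\bf Proof.} For (i), consider separately the curves contained in $W$ and all
other curves.

In (ii) we have $B+sW\equiv B+cK_V$ with $c>0$. This class is non-negative on
the $K_V$-non-negative part of the cone of curves. By Lemma 2 it is
non-negative on every $K_V$-negative extremal ray. The cone theorem shows that
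it is nef.

In (iii) the curve $R$ is not contained in $W$. By (ii), $B-\varepsilon W$ is
nef for small $\varepsilon>0$. Hence $W\cdot R\leq0$, and $R\cap W=\emptyset$.
Q.E.D.

\section{Lifting ample classes}

This section proves Proposition 2. Call a model {\it economical} if its Picard
number is the least among all models. We use the same letter for a divisor and
for its strict transform under a map that is an isomorphism in codimension
one.

\subsection{Flips away from the divisor}

{\bf Lemma 3.} {\it Let $V$ be an economical model. Let $B$ be a nef
$\Q$-divisor such that $B|_W$ and $(B+\kappa W)|_W$ are ample. Let $E$ be an
effective $\Q$-divisor such that $(V,E)$ is klt and the class $E|_W$ is nef.
Assume that $D=0$ or $E=0$.

Then there are an economical model $V^+$ and a map $V\dashrightarrow V^+$,
which is an isomorphism in codimension one and near $W$, such that $(V^+,E)$
is klt and
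$$
M=B+E+\frac1m D
$$
is nef on $V^+$.}

\medskip
The support of $E$ is allowed to contain $W$.

\medskip
{\bf Proof.} By Corollary 2 (i), $B+\kappa W$ is nef. It is big, since
$$
(B+\kappa W)^{n+1}\geq\kappa\,(B+\kappa W)^n\cdot W>0 .
$$
Choose an effective $\Theta\sim_{\Q}B+\kappa W$ such that $(V,E+\Theta)$ is
klt. By (\ref{canonical}),
$$
K_V+E+\Theta\sim_{\Q}M ,
$$
and $M$ is pseudo-effective. So the minimal model program for this pair, with
scaling of an ample divisor $H$, ends with a variety on which $M$ is nef.

We show by induction that each step is an isomorphism near $W$. It then
produces a model, so it cannot lower the Picard number and must be a flip.
Suppose this is known up to the variety $V_i$. Let $R\subset V_i$ be an
irreducible curve in the ray of the next step. Then $M\cdot R<0$, and
$(M+\lambda H)\cdot R=0$ for some $\lambda>0$ such that $M+\lambda H$ is nef on
$V_i$.

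If $D=0$, then $V_i$ is balanced. The class $(M+\lambda H)|_W$ is ample, so $R$
is disjoint from $W$ by Corollary 2 (iii).

Let $E=0$, and suppose that $R$ contains a point $w\in W$. Then $R$ is not
contained in $D$, so $D\cdot R\geq0$. For rational $\varepsilon>0$, the ample
class $B+\varepsilon H$ on $V$ has an effective representative avoiding $w$.
Its strict transform on $V_i$ also avoids $w$. Hence
$(B+\varepsilon H)\cdot R\geq0$, and in the limit $B\cdot R\geq0$. This
contradicts $M\cdot R<0$.

In both cases the exceptional locus is disjoint from $W$, which completes the
induction. The pair $(V^+,E+\Theta)$ is klt, and hence so is $(V^+,E)$. Q.E.D.

\subsection{Removing the zeros}

{\bf Lemma 4.} {\it Every economical model is balanced.}

\medskip
{\bf Proof.} Let $V$ be economical. Choose an ample divisor $A$ such that
$(A+\kappa W)|_W$ is ample, and put
$$
M_k=A+\frac km D .
$$
All $M_k$ have the same restriction to $W$. So we can apply Lemma 3
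repeatedly, with $E=0$. For every $k\geq1$ we get a model $V_k$, isomorphic to
$V$ in codimension one, on which $M_k$ is nef and big. We estimate its top
self-intersection in two ways.

Let $p$ and $q$ be the morphisms from a common resolution to $V$ and $V_k$.
Put $a=p^*A$ and $b=q^*M_k$. Both classes are nef. By the negativity lemma
$q^*A-p^*A$ is effective, and hence so is $b-a$. Therefore
\begin{equation}\label{lower}
M_k^{n+1}=b^{n+1}\geq b\cdot a^n=A^{n+1}+\frac km\,D\cdot A^n .
\end{equation}

Since $W$ is rationally connected, it carries a very free rational curve $C$.
By (\ref{normal}), $W\cdot C=-mK_W\cdot C>0$. Thus $C$ is also very free in
the smooth locus of $V_k$. Its deformations join a fixed point $w\in C$ to a
general point of $V_k$, and their $M_k$-degree is $e=A\cdot C$. It follows
that
\begin{equation}\label{upper}
M_k^{n+1}\leq e^{n+1};
\end{equation}
compare [K2, V.2.9]. Indeed, otherwise some divisor in $|lM_k|$ would have
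multiplicity greater than $le$ at $w$, and it would contain all these curves.

The number $e$ does not depend on $k$. So (\ref{lower}) and (\ref{upper}) give
$D\cdot A^n=0$, that is, $D=0$. Q.E.D.

\subsection{The volume estimate}

Fix an economical model $V$ and an ample $\Q$-divisor $A_0$ on it. We say that
a $\Q$-divisor on $V$ {\it can be made nef} if it is nef on some economical
model that is isomorphic to $V$ in codimension one.

\medskip
{\bf Lemma 5.} {\it Let $E$ be an effective $\Q$-divisor on $V$ such that
$E|_W$ is nef. Then $A_0+uE$ can be made nef for every rational $u\geq0$.}

\medskip
{\bf Proof.} Choose a rational $t>0$ such that $(tA_0+\kappa W)|_W$ is ample.
Then choose $N$ so large that $(V,\delta E)$ is klt for $\delta=tu/N$. Apply
Lemma 3 successively to the classes $B=tA_0+j\delta E$, $j=0,\dots,N-1$, with
the effective divisor $\delta E$. The hypotheses on $B|_W$ persist because
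$E|_W$ is nef. The other hypotheses are supplied by Lemma 4 and by the
preceding application. Q.E.D.

\medskip
{\bf Proof of Proposition 2.} Condition (a) holds for $W\subset V$, since it
depends only on a neighbourhood of $W$. Choose a $\Q$-divisor $L$ on $V$ with
$L|_W\in{\cal U}$, and put
$$
B_s=(1-s)A_0+sL,\qquad 0\leq s\leq1 .
$$
All the classes $B_s|_W$ are ample. By compactness there are
$\varepsilon,v>0$ such that, for all $s$, the class $(B_s-\varepsilon W)|_W$ is
ample and $(B_s|_W)^n\geq v$.

The values of $s$ for which $B_s$ is big form an interval containing $0$ and
open in $[0,1]$. Let $s_0$ be its supremum. Take rational numbers
$0\leq s<s'<s_0$ and an effective divisor $E\sim_{\Q}B_{s'}$. The class $B_s$
is a positive multiple of $A_0+uE$ for some rational $u\geq0$. By Lemma 5 it
is nef on an economical model $V'$ isomorphic to $V$ in codimension one.

By Corollary 2 (ii), $B_s-\varepsilon W$ is also nef on $V'$. Computing on
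$V'$, we find
$$
\vol(B_s)=B_s^n\cdot(B_s-\varepsilon W)+\varepsilon\,B_s^n\cdot W
\geq\varepsilon v .
$$
The volume is the same on $V$ and on $V'$, and it is continuous on
$N^1(V)_{\R}$ [L, 2.2.C]. Hence $B_{s_0}$ is big, and by openness $s_0=1$.

Take a rational $s<1$ with $B_s|_W\in{\cal U}$, and a balanced model $V'$ on
which $B_s$ is nef. By Section 1.2, $V'$ is canonical. A $\Q$-factorial
crepant terminal modification of $V'$ is an isomorphism over the smooth locus,
so it is again a balanced model. On it, add a small ample class to the pull
back of $B_s$. Q.E.D.

\section{The main construction}

We now prove Theorem 2.

\subsection{Choice of the polarization}

Since $Y$ is terminal, $K_W=\mu^*K_Y+\sum a_iE_i$, where the $E_i$ are all the
$\mu$-exceptional divisors and $a_i>0$. For $\alpha\in N^1(W)_{\R}$ write
$$
\alpha=\mu^*\alpha_Y-\sum e_iE_i,\qquad \alpha_Y=\mu_*\alpha .
$$
Then
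\begin{equation}\label{first}
K_W+t\alpha\equiv\mu^*(K_Y+t\alpha_Y)+\sum(a_i-te_i)E_i .
\end{equation}

Choose an ample divisor $H_S$ on $S$ such that $H_Y=-K_Y+\pi^*H_S$ is ample.
(If $S$ is a point, its zero class counts as ample.) Recall that
$N^1(Y)_{\R}=\R K_Y\oplus\pi^*N^1(S)_{\R}$. Hence for all $\alpha$ in a small
open neighbourhood of $\mu^*H_Y$:

\begin{itemize}
\item $\alpha_Y$ is ample;
\item $a_i-te_i>0$ for all $i$ and all $t\in[0,2]$;
\item there is a number $\tau=\tau(\alpha)\in(0,2)$ such that
$K_Y+\tau\alpha_Y$ is the pull back of an ample class on $S$.
\end{itemize}

Let ${\cal U}$ be the intersection of this neighbourhood with the ample cone.
It is non-empty because $\mu^*H_Y$ is nef. For $\alpha\in{\cal U}$ and
$t>\tau$, the class $K_Y+t\alpha_Y$ is ample and $K_W+t\alpha$ is big. For
$t<\tau$, the class $K_W+t\alpha$ is not pseudo-effective.

Take $V$ and $A$ as in Proposition 2. After a small perturbation of $A$ we may
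assume that
\begin{equation}\label{generic}
A\cdot\gamma\neq0\quad\mbox{for every non-zero }\gamma\in N_1(V)_{\Q}.
\end{equation}
Put $\alpha=A|_W\in{\cal U}$.

\subsection{The program on the ambient variety}

Since $V$ is balanced, $K_V\sim(m+1)(K_V+W)$. So the minimal model program for
the purely log terminal pair $(V,W)$ is the ordinary program for the terminal
variety $V$. Run it with scaling of $A$. As $K_V$ is not pseudo-effective, it
ends with a Mori fibre space:
$$
V=V^0\dashrightarrow V^1\dashrightarrow\dots\dashrightarrow V^N=Q
\stackrel{g}{\longrightarrow}T .
$$

Every ray that occurs is positive on the transform of $W$, so this divisor is
never contracted. Denote the transforms of $W$ and $A$ on $Q$ by $W_Q$ and
$A_Q$. The pair $(Q,W_Q)$ is purely log terminal, so $W_Q$ is normal. We have
$mK_Q+(m+1)W_Q\sim0$, and in particular $W_Q$ is $g$-ample. By Lemma 1, the
general fibre of $g$ has dimension at least two.

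Let $\lambda_0\geq\dots\geq\lambda_N=\lambda$ be the scaling numbers. Thus the
transform of $K_V+W+tA$ is nef on $V^i$ for
$\lambda_i\leq t\leq\lambda_{i-1}$, where $\lambda_{-1}=\infty$.

\medskip
{\bf Lemma 6.} {\it We have $\lambda_{N-1}>\lambda$.}

\medskip
{\bf Proof.} Suppose that $N\geq1$ and $\lambda_{N-1}=\lambda$. A general
complete intersection curve in a general fibre of $g$ lies in the open set
where $Q\dashrightarrow V^{N-1}$ is an isomorphism. On $V^{N-1}$ its class is
not proportional to the ray of the last birational step, because the curve
moves in a covering family. The transform of $K_V+W+\lambda A$ vanishes on
both classes.

Some non-zero rational combination of the two classes is orthogonal to the
transform of $K_V+W$, and hence to that of $A$. The push-forward
$N^1(V)_{\Q}\to N^1(V^{N-1})_{\Q}$ is surjective, so this contradicts
(\ref{generic}). Q.E.D.

\subsection{Restriction to the divisor}

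Let $p\colon\widehat V\to V$ and $q\colon\widehat V\to Q$ be a common
resolution on which the strict transform $\widehat W$ of $W$ is smooth. We use
the same letters for the restrictions of $p$ and $q$ to $\widehat W$. By
Lemma 6, for small $\varepsilon>0$ and all $t\in[\lambda,\lambda+\varepsilon]$,
$$
p^*(K_V+W+tA)=q^*(K_Q+W_Q+tA_Q)+F_t ,
$$
where the first term on the right is nef, and $F_t$ is effective and
$q$-exceptional. Put $N_t=(K_Q+W_Q+tA_Q)|_{W_Q}$. Restricting to $\widehat W$,
we get
\begin{equation}\label{second}
p^*(K_W+t\alpha)\equiv q^*N_t+F_t|_{\widehat W}.
\end{equation}

\medskip
{\bf Lemma 7.} {\it The effective divisor $F_t|_{\widehat W}$ is exceptional
over $W_Q$.}

\medskip
{\bf Proof.} Let $\Gamma\subset\widehat W$ be a prime divisor that is not
exceptional over $W_Q$. The divisor $F_t$ depends only on the $\R$-linear
equivalence class of $A$. So we may assume that $A$ is effective and does not
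contain $p(\Gamma)$. Write
$$
K_{\widehat V}+\widehat W=p^*(K_V+W)+E_p=q^*(K_Q+W_Q)+E_q ,
$$
with $E_p$ and $E_q$ exceptional for $p$ and $q$ respectively. Then
$$
F_t=E_q-E_p+t\,p^*A-t\,q^*A_Q .
$$
By adjunction, $E_p|_{\widehat W}=K_{\widehat W/W}\geq0$. Also
$q_*(E_q|_{\widehat W})=-\Diff$, where $\Diff\geq0$ is the different on $W_Q$
[K3, Ch.~16]. The divisor $p^*A$ does not contain $\Gamma$, and $q^*A_Q$ is
effective and does not contain $\widehat W$. Hence the coefficient of $\Gamma$
in $F_t|_{\widehat W}$ is at most zero. Q.E.D.

\medskip
{\bf End of the proof of Theorem 2.} The nef class $N_\lambda$ is numerically
trivial on the fibres of $W_Q\to T$. These have positive dimension, so
$N_\lambda$ is not big. By (\ref{second}) and Lemma 7, $K_W+\lambda\alpha$ is
pseudo-effective and not big. Therefore $\lambda=\tau$. We may assume that
$\tau+\varepsilon\leq2$.

For $t\in[\tau,\tau+\varepsilon]$, formulae (\ref{first}) and (\ref{second})
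give two decompositions of $p^*(K_W+t\alpha)$. Each is the sum of a nef class
pulled back from a birational image of $\widehat W$ and an effective divisor
exceptional over that image. The negativity lemma, applied over $Y$ and then
over $W_Q$, shows that the two exceptional parts are equal. Thus
$$
q^*N_t\equiv(\mu p)^*(K_Y+t\alpha_Y).
$$

For $t>\tau$ the class $K_Y+t\alpha_Y$ is ample. So every curve on
$\widehat W$ contracted by $q$ is contracted by $\mu p$, and $\mu p$ factors
through a birational morphism $\nu\colon W_Q\to Y$. The relation
\begin{equation}\label{compare}
N_t\equiv\nu^*(K_Y+t\alpha_Y)
\end{equation}
holds on an interval, and both sides are affine in $t$. Hence it holds for
$t=0$:
$$
K_{W_Q}+\Diff\equiv\nu^*K_Y .
$$

Since $Y$ is terminal, $K_{W_Q}=\nu^*K_Y+E$, where $E$ is effective and
contains every $\nu$-exceptional divisor. The effective $\Q$-Cartier divisor
$E+\Diff$ is numerically trivial, so it is zero. Thus $\Diff=0$ and $\nu$
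contracts no divisor. As $Y$ is $\Q$-factorial, $\nu$ is an isomorphism.
Identify $W_Q$ with $Y$.

It remains to compare the bases. By (\ref{compare}) with $t=\tau$, every curve
in $Y$ contracted by $g$ is contracted by $\pi$. Such curves exist, and $Y/S$
has relative Picard number one. So $g|_Y$ and $\pi$ contract exactly the same
curves. The divisor $Y$ is ample on the general fibre of $g$, which is normal
of dimension at least two. Hence $g|_Y$ is surjective with connected general
fibre. As $T$ is normal, $T=S$ and $g|_Y=\pi$. By construction, the map
$P\dashrightarrow Q$ induces $\chi$. Q.E.D.

\section{Applications}

\subsection{Fibres and discriminants}

Let $g\colon Q\to S$ be as in Theorem 2. The integral Weil divisor
$H=-(K_Q+Y)$ is $g$-ample and satisfies
\begin{equation}\label{index}
Y\sim mH,\qquad -K_Q\sim(m+1)H .
\end{equation}
If $\pi$ has relative dimension $k$, then a general fibre $F$ of $g$ is a
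terminal Fano variety of dimension $k+1$, and $K_F$ is divisible by $m+1$ in
its class group.

\medskip
{\bf Proof of Theorem 3 (iii).} We may assume $m\geq2$. Given a fibration into
uniruled varieties of dimension at most $k$, the relative minimal model program
produces a Mori fibre space $Y\to S$ of relative dimension $l\leq k$. By
Birkar's theorem [B], terminal Fano varieties of dimension at most $k+1$ are
bounded. So $F$ has a very ample divisor $A_F$ with $-K_F\cdot A_F^l$ bounded
in terms of $k$. By (\ref{index}), this positive integer is divisible by
$m+1$. Q.E.D.

\medskip
Next we recall some standard formulae. Let $\pi\colon Y\to S$ be a standard
conic bundle, and put ${\cal E}=\pi_*\OO_Y(-K_Y)$. Then $Y$ is a divisor in the
$\PP^2$-bundle $\PP({\cal E})$, and the tautological class $\xi$ restricts to
$-K_Y$. The kernel of
$$
\Sym^2{\cal E}\to\pi_*\OO_Y(-2K_Y)
$$
is a line bundle, which we write as $\OO_S(-J)$. Omitting pull backs from the
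notation, and writing $e=c_1({\cal E})$, we have
$$
Y\sim2\xi+J,\qquad K_{\PP({\cal E})}\sim-3\xi+K_S+e,\qquad
\Delta\sim2e+3J .
$$
Adjunction gives $K_S+e+J\sim0$. Therefore
\begin{equation}\label{conic}
J\sim2K_S+\Delta,\qquad 2K_{\PP({\cal E})}+3Y\sim2K_S+\Delta .
\end{equation}

\medskip
{\bf Proof of Theorem 3 (ii).} A fibration into rational curves yields a Mori
fibre space $Y\to S$ of relative dimension one. Then $F$ is a smooth del Pezzo
surface whose canonical class is divisible by $m+1\geq3$. Hence $m=2$,
$F=\PP^2$, and $H|_F$ is a line. This proves the assertion for $m\geq3$.

Now let $m=2$ and let $Y\to S$ be standard. Since $(Q,Y)$ is purely log
terminal with zero different, $Q$ is smooth at every codimension one point of
$Y$ [K3, 16.6]. The sheaves $\OO_Q(H)$ and $\OO_Q(H-Y)$ are Cohen--Macaulay
[KM, 5.25]. So their quotient is a Cohen--Macaulay sheaf with support $Y$,
which agrees with $\OO_Y(-K_Y)$ outside codimension two. We obtain an exact
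sequence
$$
0\to\OO_Q(H-Y)\to\OO_Q(H)\to\OO_Y(-K_Y)\to0 .
$$
By (\ref{index}), $H-Y\sim-H\sim K_Q+2H$. Hence $g_*\OO_Q(H-Y)=0$, and
$R^1g_*\OO_Q(H-Y)=0$ by the vanishing theorem. Thus
$g_*\OO_Q(H)\cong{\cal E}$.

The multiplication map
$$
\Sym^2{\cal E}\to g_*\OO_Q(2H)\cong g_*\OO_Q(Y)
$$
is injective, as one sees on the general fibre $\PP^2$. It sends $\OO_S(-J)$
into the subsheaf of sections vanishing on $Y$, which is $g_*\OO_Q=\OO_S$. So
$|J|\neq\emptyset$, and (\ref{conic}) completes the proof. Q.E.D.

\medskip
{\bf Proof of Theorem 3 (i).} Suppose that $X$ is birational to
$Y=\PP^1\times S$, with $S$ smooth and projective. Then $Y\to S$ is a standard
conic bundle with $\Delta=0$. The base is rationally connected of positive
dimension, so $|2K_S|=\emptyset$. By part (ii), $m=1$.

Suppose further that $P$ is not birational to $X\times\PP^1$. Then Theorem 2
applies. The canonical class of $F$ is divisible by two, so
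$F\cong\PP^1\times\PP^1$, and $|Y|$ embeds the generic fibre of $g$ as a
quadric surface over ${\mathbb C}(S)$. This quadric has a rational point,
coming from a section of $Y\to S$, so it is rational. Thus $P$ is birational
to $\PP^2\times S$, and hence to $X\times\PP^1$. This is a contradiction.
Q.E.D.

\subsection{Examples}

{\bf Proof of Corollary 1.} We may assume that the variety in question is
rationally connected. By Theorem 3, it suffices to find a $2$-embedding of a
smooth birational model.

(i) A nef line bundle on $P$ has a section, and $3X=(2K_P+3X)-2K_P$ is ample.
So Theorem 1 applies.

(ii) Omit an equation of degree $d$, and let $P'$ be the complete intersection
defined by the remaining equations. It is smooth along the ample divisor $X$,
so its singularities are isolated. A general hyperplane section $Z$ of $P'$ is
a smooth Fano variety, so the affine cone over $Z$ has rational singularities.
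Rescaling the affine coordinates degenerates $P'\setminus Z$ to this cone and
moves every point towards the vertex. Rational singularities are open in flat
families [E]. Hence $P'$ has rational Gorenstein, and therefore canonical,
singularities.

Let $P\to P'$ be a resolution that is an isomorphism over the smooth locus.
Then $mK_P+(m+1)X$ is the pull back of $\OO(d-mr)$ plus an effective
exceptional divisor. Condition (a) holds by the Lefschetz theorem. Thus
$X\subset P$ is an $m$-embedding for every $m\leq d/r$. In particular, parts
(ii) and (iii) of Theorem 3 also apply to these varieties.

(iii) Embed the cover $X$ in the total space of $L$, and compactify the latter
to a $\PP^1$-bundle $P$ by a section $Z_\infty$. Then
$$
K_P\sim K_Z-L-2Z_\infty,\qquad X\sim kL+kZ_\infty ,
$$
so that
$$
2K_P+3X\sim2K_Z+(3k-2)L+(3k-4)Z_\infty .
$$
This gives (b). Let $B$ be the branch divisor. The non-trivial eigenspaces of
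the covering group on $H^2(X,{\mathbb C})$ are groups $H^2_c$ of local systems
on $Z\setminus B$. They vanish, because $Z\setminus B$ is smooth and affine of
dimension at least three. This gives (a).

(iv) Blow up the singular points in $\PP^{n+1}$. Let $E_i$ be the exceptional
divisors, $\mu_i$ the multiplicities, and $h$ the hyperplane class. The strict
transform $X$ is smooth, and
$$
2K_P+3X\sim(3d-2n-4)h+\sum(2n-3\mu_i)E_i .
$$
This gives (b). Condition (a) follows from $\Q$-factoriality, since each
$E_i\cap X$ is irreducible.

(v) By (\ref{conic}), the embedding $Y\subset\PP({\cal E})$ satisfies (b) with
$m=2$. It satisfies (a) because $Y/S$ has relative Picard number one. Q.E.D.

\section*{References}
{\small\parindent=0pt\parskip=4pt

[AO] M. Andreatta and G. Occhetta, Ample vector bundles with sections
vanishing on special varieties, arXiv:math/9807082.

[B] C. Birkar, Singularities of linear systems and boundedness of Fano
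varieties, Ann. of Math. {\bf 193} (2021), 347--405.

[BCHM] C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal
models for varieties of log general type, J. Amer. Math. Soc. {\bf 23} (2010),
405--468.

[BI] M. Beltrametti and P. Ionescu, A view on extending morphisms from ample
divisors, arXiv:0907.2338.

[CCKKM] L. Carazolli, L. Cavenaghi, L. Katzarkov, M. Kontsevich and
P. A. Muniz Martins, A quantum connection approach to rationality,
arXiv:2610.06669.

[CHL] J. Cai, A. Harder and S. Lee, Irrational families of Fano weighted
complete intersection fourfolds, arXiv:2610.18489.

[CKPZ] L. Cavenaghi, L. Katzarkov, D. Pomerleano and Z. Zhang, An atomic
approach to Shokurov's conic-bundle conjecture, arXiv:2610.41174.

[dF] T. de Fernex, Birationally rigid hypersurfaces, Invent. Math. {\bf 192}
(2013), 533--566; erratum, {\bf 203} (2016), 675--680.

[E] R. Elkik, Singularit\'es rationnelles et d\'eformations, Invent. Math.
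{\bf 47} (1978), 139--147.

[H] J. Hotchkiss, The rationality problem for hypersurfaces of degree at least
five, arXiv:2610.10509.

[HM] C. Hacon and J. McKernan, Existence of minimal models for varieties of
log general type II, J. Amer. Math. Soc. {\bf 23} (2010), 469--490.

[IM] V. A. Iskovskikh and Yu. I. Manin, Three-dimensional quartics and
counterexamples to the L\"uroth problem, Math. USSR Sb. {\bf 15} (1971),
141--166.

[K1] J. Koll\'ar, Nonrational hypersurfaces, J. Amer. Math. Soc. {\bf 8}
(1995), 241--249.

[K2] J. Koll\'ar, Rational Curves on Algebraic Varieties, Springer, 1996.

[K3] J. Koll\'ar et al., Flips and Abundance for Algebraic Threefolds,
Ast\'erisque {\bf 211}, 1992.

[KM] J. Koll\'ar and S. Mori, Birational Geometry of Algebraic Varieties,
Cambridge University Press, 1998.

[KMM] Y. Kawamata, K. Matsuda and K. Matsuki, Introduction to the minimal
model problem, Adv. Stud. Pure Math. {\bf 10} (1987), 283--360.

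[L] R. Lazarsfeld, Positivity in Algebraic Geometry I, Springer, 2004.

[Mo] S. Mori, Flip theorem and the existence of minimal models for 3-folds,
J. Amer. Math. Soc. {\bf 1} (1988), 117--253.

[MP] M. Mella and E. Polastri, Equivalent birational embeddings II: divisors,
arXiv:0906.4859.

[P1] A. V. Pukhlikov, Birationally rigid Fano hypersurfaces,
arXiv:math/0201302.

[P2] A. V. Pukhlikov, Birational geometry of Fano hypersurfaces of index two,
arXiv:1310.2572.

[PS] Yu. Prokhorov and V. Shokurov, Tetragonal conic bundles,
arXiv:2611.09365.

[Sa] V. G. Sarkisov, On conic bundle structures, Math. USSR Izv. {\bf 20}
(1983), 355--390.

[Sch] S. Schreieder, Stably irrational hypersurfaces of small slopes,
J. Amer. Math. Soc. {\bf 32} (2019), 1171--1199.

[T] B. Totaro, Hypersurfaces that are not stably rational, J. Amer. Math.
Soc. {\bf 29} (2016), 883--891.

[W] J. Wi\'sniewski, On contractions of extremal rays of Fano manifolds,
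J. reine angew. Math. {\bf 417} (1991), 141--157.

[Z] Z. Zhuang, Birational superrigidity and K-stability of Fano complete
intersections of index 1, Duke Math. J. {\bf 169} (2020), 2205--2229.

}

\end{document}
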